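\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\Cx{\mathbb{C}}
\def\Sg{\Sigma}
\def\Lm{\Lambda}
\def\sgn{\Sigma_{g,n}}
\def\mgn{\mathcal{M}_{g,n}}
\def\hgn{\mathcal{H}_{g,n}}
\def\cA{\mathcal{A}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cU{\mathcal{U}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\Hom{\operatorname{Hom}}
\def\Mat{\operatorname{Mat}}
\def\GL{\operatorname{GL}}
\def\tr{\operatorname{tr}}
\def\lk{\operatorname{lk}}
\def\id{\operatorname{id}}
\def\dv{\operatorname{div}}

\begin{document}

\title{Free quotients of the cobordism group of homology cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}

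\begin{abstract}
The homology cobordism group of homology cylinders over a surface
contains the mapping class group, and Cha, Friedl and Kim showed that
it has large abelian quotients. We prove that, for every surface of
negative Euler characteristic, it maps onto a free group of infinite
rank by a homomorphism which kills the mapping class group. Thus every
countable group is a quotient. This answers questions of
Cha--Friedl--Kim for these surfaces. The proof uses twisted torsion to
split off a free factor from the image of the group in the outer
automorphism group of the Malcev completion. The Torelli subgroup, the
terms of the Johnson filtration, and the concordance groups of string
links with at least two strands also map onto a free group of infinite
rank.
\end{abstract}

\maketitle

\section{Introduction}

Let $\sgn$ be a compact connected oriented surface of genus $g$ with
$n$ boundary circles, and let $\mgn$ be its mapping class group, with
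the boundary fixed pointwise. Goussarov \cite{Go99} and Habiro
\cite{Ha00} introduced \emph{homology cylinders}, which are cobordisms
from $\sgn$ to itself having the homology of a product. Garoufalidis
and Levine \cite{GL05,Le01} formed a group $\hgn$ from their homology
cobordism classes. This group contains $\mgn$. It has a smooth and a
topological version, and everything below holds for both.

A basic problem is to understand how far $\hgn$ is from $\mgn$. One
measure of the difference is the quotient $\hgn/\langle\mgn\rangle$ by
the normal closure of $\mgn$. Cha, Friedl and Kim \cite{CFK11} showed
that this quotient maps onto $(\Z/2)^\infty$ if $b_1(\sgn)>0$, and onto
$\Z^\infty$ if $n>1$. They asked whether it is non-abelian, and whether
even the monoid of homology cylinders has a non-abelian quotient in
which $\mgn$ is trivial. They also asked whether the abelianization of
$\hgn$ has infinite rank for $g>0$ and $n\le1$
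\cite[Section~8, Questions~8, 7 and~2]{CFK11}.

Massuyeau and Sakasai \cite{MS20} later constructed a nonzero
homomorphism $\mathcal{H}_{g,1}\to\mathbb{Q}$ for $g\ge1$. In genus
zero, the closely related quotient of the string link concordance
group by the normal closure of the pure braids was shown to be
non-abelian by Kuzbary \cite{Ku20}, and non-solvable by Di Prisa and
Framba \cite{DF23}.

We denote by $F_\infty$ the free group of countably infinite rank. Our
main result is the following.

\begin{theorem}\label{thm:main}
If $\chi(\sgn)<0$, then there is an epimorphism
\[
\Phi\colon\hgn\longrightarrow F_\infty
\]
which is trivial on $\mgn$. In particular, every countable group is a
quotient of $\hgn/\langle\mgn\rangle$.
\end{theorem}

This answers all three questions for these surfaces. For the sphere,
the disk and the annulus the group $\hgn$ is abelian, so the conclusion
fails. The torus is the only surface for which we do not decide it.

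Theorem~\ref{thm:main} comes from a structure theorem. The group
$\hgn$ acts by outer automorphisms on the complex Malcev completion of
$\pi_1(\sgn)$. This is the action which underlies the Johnson
homomorphisms. Let $G_{g,n}$ be the image of $\hgn$ in the outer
automorphism group.

\begin{theorem}\label{thm:split}
If $\chi(\sgn)<0$, then there is a free product decomposition
\[
G_{g,n}=F_\infty*G'
\]
in which the image of $\mgn$ is conjugate into $G'$.
\end{theorem}

A basis of the free factor can be chosen arbitrarily deep in the
Johnson filtration and, in genus zero, to consist of string links. This
gives the following.

\begin{theorem}\label{thm:sub}
\leavevmode
\begin{enumerate}
\item If $\chi(\sgn)<0$, then the Torelli subgroup of $\hgn$, and each
  term of its Johnson filtration, maps onto $F_\infty$.
\item For $m\ge2$, the quotient of the concordance group of
  $m$--component string links by the normal closure of the pure braid
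  group maps onto $F_\infty$.
\end{enumerate}
\end{theorem}

We start from the method of \cite{CFK11}. The torsion of a homology
cylinder is a Laurent polynomial, and its factorization is a crossed
homomorphism to the permutation module on the irreducible polynomials.
Summing over orbits gives abelian quotients. On the other hand, by the
theorem of Dicks and Dunwoody \cite{DD89}, a crossed homomorphism to a
\emph{free} module gives an action on a tree. The ordinary torsion
cannot be used in this way, because the Torelli subgroup fixes every
polynomial.

We therefore twist the torsion by the universal deformation of the
trivial $N$--dimensional representation and let $N$ tend to infinity.
We call the resulting sequences of prime factors \emph{stable primes}.
The key fact is that they are rigid: an automorphism of the Malcev
completion which is trivial on homology and fixes a stable prime is
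inner (Theorem~\ref{thm:rigid}).

Non-commutative torsion of homology cylinders was studied by Sakasai
\cite{Sa08} and Kitayama \cite{Ki12}. Our twisted torsion is
essentially the torsion over the completed group ring of Nozaki, Sato
and Suzuki \cite{NSS23}, evaluated in matrix representations. The idea
of studying non-commutative factorization through determinants of
matrices of all sizes appears, for free algebras, in work of Helton,
Klep and Vol\v{c}i\v{c} \cite{HKV18}.

Section~\ref{sec:malcev} contains algebraic preliminaries. In
Section~\ref{sec:torsion} we construct the crossed homomorphism and
prove rigidity. Examples are built in Section~\ref{sec:examples}.
Theorems~\ref{thm:main} and~\ref{thm:split} are proved in
Section~\ref{sec:free}, and Theorem~\ref{thm:sub} in
Section~\ref{sec:sub}.

Throughout, $\Sg=\sgn$ has negative Euler characteristic. We write
$\pi=\pi_1(\Sg)$, and $\pi_d$ for the $d$-th term of its lower central
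series. We write $H=H_1(\Sg;\Z)$, which has rank $\nu\ge2$. Elements of
a group ring of $H$ are written $\sum c_ht^h$. A bar denotes the usual
involution of a group ring, and $\doteq$ denotes equality up to a unit.

\section{Homology cylinders and the Malcev completion}
\label{sec:malcev}

\subsection{The action on the completed group algebra}

We follow the conventions of \cite[Section~2]{CFK11}. A homology
cylinder is a compact oriented $3$--manifold $M$ with two embeddings
$i_\pm\colon\Sg\to\partial M$, each of which induces an isomorphism
$H_*(\Sg)\to H_*(M)$. The map $i_+$ preserves orientation and $i_-$
reverses it. They agree on $\partial\Sg$, and their images $\Sg_\pm$
cover $\partial M$ and have disjoint interiors. The product $M\cdot M'$
is formed by gluing $\Sg_-\subset M$ to $\Sg_+\subset M'$. Two homology
cylinders have the same class in $\hgn$ if $M\cup-M'$ bounds a compact
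oriented $4$--manifold $W$ with $H_*(W,M)=H_*(W,M')=0$.

Let $\Lm$ be the completion of $\Cx[\pi]$ at its augmentation ideal,
with its filtration $\Lm\supset I\supset I^2\supset\cdots$. We put
$I^\infty=0$. This is a complete Hopf algebra. The Malcev completion of
$\pi$ is the group of elements $\exp(y)$ with $y\in\Lm$ primitive. By
\cite{Qu68,La70}, the graded algebra $\Pi=\bigoplus_d I^d/I^{d+1}$ is
the tensor algebra on $\Pi_1=H\otimes\Cx$ if $n>0$. If $n=0$, it is the
quotient of the tensor algebra by the ideal generated by
\[
\omega=\sum_{i=1}^g[a_i,b_i],
\]
where $\{a_i,b_i\}$ is any symplectic basis of $\Pi_1$. In both cases
$\Pi$ is the enveloping algebra of the Lie algebra
$\fl=\bigoplus_{d\ge1}\fl_d$ generated by $\Pi_1$, and $\fl_d$ consists
of the classes of the primitive elements in $I^d$.

We write $O(d)$ for an element of $I^d$. For $w\in\Pi_d$, the formula
$p=w+O(d+1)$ means that $p$ lies in $I^d$ and has class $w$. The same
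notation is used coefficientwise in the ring $\Lm[H]$, in which the
elements $t^h$ are central.

Let $\cA$ be the group of continuous Hopf algebra automorphisms
$\varphi$ of $\Lm$ whose action $\varphi_*$ on $\Pi_1$ restricts to an
automorphism of $H$. We call $\varphi$ \emph{inner} if it is
conjugation by an element of the Malcev completion. The group $\cA$
acts on $\Lm[H]$ by $\varphi(p\,t^h)=\varphi(p)\,t^{\varphi_*h}$.

Let $M$ be a homology cylinder, and join the base points of $\Sg_\pm$
by a path. By Stallings' theorem \cite{St65}, the maps $i_\pm$ induce
isomorphisms on all lower central quotients. Hence they induce
isomorphisms $\hat\imath_\pm$ from $\Lm$ to the completion of
$\Cx[\pi_1(M)]$. Put
\[
\sigma(M)=\hat\imath_+^{-1}\hat\imath_-\in\cA .
\]
Modulo inner automorphisms this is independent of the path. By
Stallings' theorem applied to $W$, it depends only on the homology
cobordism class. We obtain a homomorphism from $\hgn$ to the quotient
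of $\cA$ by the inner automorphisms. Its image is the group
$G=G_{g,n}$ of the introduction. The action of $G$ on $H$ preserves the
intersection form and fixes the boundary classes (see
\cite[Section~3.3]{CFK11}). In particular it is trivial if $g=0$.

\subsection{Universal representations}

For $N\ge1$, let $S_N$ be the coordinate ring of the scheme of algebra
homomorphisms $\Pi\to\Mat_N(\Cx)$, and let
$X_N\colon\Pi\to\Mat_N(S_N)$ be the tautological homomorphism.

Let $(R_N,\fm)$ be the complete local ring of the complex scheme
$\Hom(\pi,\GL_N)$ at the trivial representation. The universal
representation extends to
\[
\rho_N\colon\Lm\longrightarrow\Mat_N(R_N),\qquad
\rho_N(I^d)\subset\Mat_N(\fm^d).
\]
By the universal property, $\cA$ acts on $R_N$ by local automorphisms
in such a way that $\varphi\circ\rho_N=\rho_N\circ\varphi$.

\begin{lemma}\label{lem:domain}
The ring $S_N$ is a domain. It is the associated graded ring of $R_N$,
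and $X_N$ is the associated graded map of $\rho_N$.
\end{lemma}

\begin{proof}
If $n>0$, then $S_N$ is a polynomial ring and $R_N$ is the
corresponding power series ring.

Suppose that $n=0$, so that $g\ge2$. Then $\Pi$ is the preprojective
algebra of the quiver with one vertex and $g$ loops. It has a simple
representation of dimension $N$: send all the $b_i$ to zero and
$a_1,a_2$ to generators of $\Mat_N(\Cx)$. Under this hypothesis,
Crawley-Boevey's theorem \cite[Theorem~1.2]{CB01} says that $S_N$ is a
domain of dimension $(2g-1)N^2+1$.

The ring $R_N$ is the quotient of a power series ring in $2gN^2$
variables by the entries of the surface relation. A product of
commutators has determinant one, so $N^2-1$ of these entries generate
the ideal. Thus $\dim R_N\ge\dim S_N$. The relation has leading term
$\omega$, so $S_N$ surjects onto the associated graded ring of $R_N$.
By dimension the surjection is an isomorphism.
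\end{proof}

\subsection{Traces and commutators}

For free algebras, part (3) of the next lemma goes back to Alekseev,
Kawazumi, Kuno and Naef \cite[Appendix~A]{AKKN18}.

\begin{lemma}\label{lem:trace}
Let $v\in\Pi_1$ be nonzero and let $w\in\Pi_r$, where $r\ge1$.
\begin{enumerate}
\item The characteristic polynomial of $X_N(v)$ is irreducible over the
  fraction field of $S_N$.
\item If $[v,w]=0$, then $w\in\Cx v^r$.
\item Suppose that for infinitely many $N$ we have $\tr X_N(wv^k)=0$
  for all $k\ge0$. Then $w\in[v,\Pi_{r-1}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $\Pi_1$ containing $v$. If $n=0$, choose it to be
symplectic, with $a_1=v$.

(1) If $n>0$, then $X_N(v)$ is a generic matrix and the statement is
classical. If $n=0$, consider the linear subspace
$Z\subset\operatorname{Spec}S_N$ on which all the $b_i$ vanish. At a
general point of $Z$ the matrices $a_i$ have scalar common centralizer,
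so the map to $\mathfrak{sl}_N$ defined by $\omega$ is a submersion.
Hence the local ring of $S_N$ at the generic point of $Z$ is regular,
and so integrally closed. Monic factors of the characteristic
polynomial have coefficients in this local ring. They therefore
restrict to factors on $Z$, where $X_N(v)$ is a generic matrix.

(2) If $n>0$, call every word in the basis \emph{reduced}. If $n=0$,
call a word reduced if it does not contain $a_2b_2$, and read
$\omega=0$ as the rewriting rule
\[
a_2b_2\longmapsto b_2a_2-\sum_{i\ne2}[a_i,b_i].
\]
Each word produced by the rule either has fewer letters $a_2,b_2$, or
has equally many and fewer pairs in which $a_2$ precedes $b_2$ within a
maximal run of these two letters. So rewriting terminates. Two
occurrences of $a_2b_2$ never overlap, so the result is independent of
the order of rewriting \cite{Be78}. Thus the reduced words form a basis
of $\Pi$. Multiplication by $v$ on either side preserves reduced words,
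and (2) follows from the same statement in a free algebra.

(3) Fix $k>r$, and choose $N\ge r+k$ for which the hypothesis holds. We
first show that $wv^k\in[\Pi,\Pi]$. We use two theorems of Procesi
\cite{Pr76} on tuples of $N\times N$ matrices. First, the polynomial
matrix-valued functions which are equivariant under conjugation are
spanned by words multiplied by products of traces of words. Second, the
traces of distinct nonempty cyclic words satisfy no polynomial relation
of degree at most $N$ in the matrices.

Let $T$ be the tensor algebra on $\Pi_1$, let $z\in T$ be a homogeneous
lift of $wv^k$, and put $\omega=0$ if $n>0$. The hypothesis says that
$\tr z=\tr(\omega P)$ on all tuples of matrices, for some homogeneous
polynomial matrix-valued function $P$. By averaging over the unitary
group we may assume that $P$ is equivariant. By the first theorem there
is $z'\in T$ such that $\tr(z-\omega z')$ is a linear combination of
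products of at least two traces of nonempty words. By the second,
$z-\omega z'\in[T,T]$. Hence $wv^k\in[\Pi,\Pi]$.

If $n>0$, the cyclic words form a basis of $\Pi/[\Pi,\Pi]$. If $n=0$,
this space is spanned by the cyclic words subject to the rewriting
rule. Define the weight of a word to be the number of letters $a_1$
minus the number of letters $b_1$. The rule preserves weight, and a
cyclic word of positive weight contains a letter other than $a_2,b_2$.
The argument in (2) therefore shows that the reduced cyclic words of
positive weight are linearly independent in $\Pi/[\Pi,\Pi]$.

Modulo $[v,\Pi_{r-1}]$ we can write $w=\sum_m c_m\,mv^{r-|m|}$, where
$m$ runs over reduced words, possibly empty, which neither begin nor
end with $v$. Since $k>r$, the cyclic words $mv^{r-|m|+k}$ are
distinct. They are reduced, and have positive weight if $n=0$. Thus all
the $c_m$ vanish.
\end{proof}

\begin{lemma}\label{lem:pointwise}
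Let $r\ge2$, and let $E\colon\Pi_1\to\fl_r$ be a linear map such that
$E(v)\in[v,\Pi_{r-1}]$ for every $v$. Then there is $y\in\fl_{r-1}$
such that $E(v)=[v,y]$ for every~$v$.
\end{lemma}

\begin{proof}
By the Poincar\'e--Birkhoff--Witt theorem, $\fl$ has a graded
complement in $\Pi$ which is invariant under the adjoint action of
$\fl$. Hence $E(v)\in[v,\fl_{r-1}]$. On the projective space of lines
in $\Pi_1$, the bracket defines a map of vector bundles
$\fl_{r-1}\otimes\cO\to\fl_r\otimes\cO(1)$. By
Lemma~\ref{lem:trace}(2) it has constant rank, with kernel $\cO(-1)$ if
$r=2$ and kernel zero if $r>2$. The map $E$ is a global section of the
image. Since $H^1(\cO(-1))=0$, it lifts to a global section $y$ of
$\fl_{r-1}\otimes\cO$.
\end{proof}

\section{Twisted torsion of homology cylinders}
\label{sec:torsion}

\subsection{The torsion invariants}

Let $L_N$ be the fraction field of $R_N$. For a square matrix $A$ over
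$\Lm[H]$, put
\[
\Delta_N(A)=\det\rho_N(A)\in R_N[H]\subset L_N[H].
\]
Let $\Delta_0(A)\in\Cx[H]$ be the determinant of $A$ modulo $I$. Then
\begin{equation}\label{eq:delta}
\Delta_N(A)\equiv\Delta_0(A)^N\pmod{\fm},\qquad
\Delta_N(\varphi A)=\varphi\,\Delta_N(A)\quad(\varphi\in\cA).
\end{equation}
Inner automorphisms fix $\Delta_N(A)$.

For a homology cylinder $M$, identify $H_1(M)$ with $H$ using $i_+$,
and define a ring homomorphism
\[
\theta_M\colon\Cx[\pi_1(M)]\longrightarrow\Lm[H],\qquad
\gamma\longmapsto\hat\imath_+^{-1}(\gamma)\,t^{[\gamma]}.
\]
For the product cylinder we write simply
$\theta\colon\Cx[\pi]\to\Lm[H]$.

Each of the pairs $(M,\Sg_\pm)$ has a handle decomposition with equally
many $1$-- and $2$--handles and no other handles. The relative chain
complex of the universal cover is a complex of free left
$\Z[\pi_1(M)]$--modules, given by one square matrix. Let $A_\pm(M)$ be
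the image of this matrix under $\theta_M$. Note that the same map
$\theta_M$ is used for both signs. The polynomials $\Delta_0(A_\pm(M))$
take the value $\pm1$ at $t=1$, and $\Delta_0(A_+(M))$ is the torsion
$\tau(M)$ of \cite{CFK11}. We put
\[
\tau_N^\pm(M)=\Delta_N(A_\pm(M)).
\]
This is nonzero by \eqref{eq:delta}. It is the Reidemeister torsion of
$(M,\Sg_\pm)$ for the representation $\rho_N\theta_M$, so it is well
defined up to a unit of $L_N[H]$. We refer to \cite{Mi66} for the
standard properties of torsion.

\begin{lemma}\label{lem:product}
We have $\tau_N^\pm(M\cdot M')\doteq
\tau_N^\pm(M)\cdot\sigma(M)\big(\tau_N^\pm(M')\big)$.
\end{lemma}

\begin{proof}
The map $\theta_{M\cdot M'}$ restricts to $\theta_M$ on $\pi_1(M)$ and
to $\sigma(M)\theta_{M'}$ on $\pi_1(M')$. Stacking handle
decompositions gives a block triangular matrix whose diagonal blocks
are $A_\pm(M)$ and $\sigma(M)A_\pm(M')$.
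\end{proof}

The next lemma rests on the fact that the ratio of the two torsions is
the determinant of a Magnus representation; compare \cite{Sa08,NSS23}.

\begin{lemma}\label{lem:inner}
If $\sigma(M)$ is inner, then $\tau_N^+(M)\doteq\tau_N^-(M)$ in
$L_N[H]$.
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_\nu$ correspond to a basis of $H$. Let
$B=R_N[[t_1-1,\dots,t_\nu-1]]$, let $Q$ be its fraction field, and let
$\pi_1(M)$ act on $V=Q^N$ by $\rho_N\theta_M$. The action on $B^N$ is
trivial modulo the maximal ideal of $B$, so it extends continuously to
the completed group algebra. Let $V_\pm$ be the $\pi$--modules obtained
from $V$ through $i_\pm$. By hypothesis
$\hat\imath_-=h\,\hat\imath_+h^{-1}$ for some $h=\exp(y)$ with $y$
primitive. Thus $h$ is an isomorphism $V_+\to V_-$.

The maps $i_\pm^*\colon H^*(M;V)\to H^*(\Sg;V_\pm)$ are isomorphisms.
If $[\gamma]\ne0$, then $\gamma-1$ acts invertibly on $V$. So there are
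no invariants or coinvariants, and these groups vanish outside degree
one.

We claim that $i_-^*=h_*i_+^*$. The space $H^1(M;V)$ is spanned by
crossed homomorphisms $z\colon\pi_1(M)\to B^N$. The formula
$\tilde z(\gamma-1)=z(\gamma)$ defines a module homomorphism on the
augmentation ideal. It is continuous, so it extends to the completion.
For $\gamma\in\pi$ and $x=i_+(\gamma)$ we get
\[
z(i_-(\gamma))=\tilde z\big(h(x-1)h^{-1}\big)
=h\big(z(x)+(x-1)\,\tilde z(h^{-1}-1)\big).
\]
The last term is a coboundary, which proves the claim.

Choose a basis of $H^1(M;V)$ and transport it to $H^1(\Sg;V_\pm)$. For
either sign, the torsion of $M$ is the product of the torsions of
$(\Sg;V_\pm)$ and $(M,\Sg_\pm)$ \cite[Theorem~3.2]{Mi66}. By the claim,
$h$ induces an isomorphism $C^*(\Sg;V_+)\to C^*(\Sg;V_-)$ which
respects the cohomology bases. Its matrix has one block $h$ for each
cell. Hence
\[
f=\tau_N^+(M)/\tau_N^-(M)
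\]
equals $(\det h)^{\pm\chi(\Sg)}$ times a unit of $L_N[H]$.

Modulo the closed span of commutators, $y$ is a linear combination of
logarithms of elements of $\pi_1(M)$. So $\det h=\exp(\tr y)$ is a unit
of $R_N$ times a product of complex powers of the $t_i$. Thus the
logarithmic derivatives $t_i\partial_if/f$ are constant. A prime
$\alpha\in L_N[H]$ occurring in $f$ would therefore divide every
$t_i\partial_i\alpha$. Comparing Newton polytopes, the quotients would
lie in $L_N$, and $\alpha$ would be a monomial. Hence no prime occurs
in~$f$.
\end{proof}

\subsection{Admissible matrices and their roots}

For $s=\sum s_ht^h\in\Cx[H]$ and a character
$\zeta\colon H\to\Cx^\times$, put
\[
v(\zeta)=\sum_h s_h\,\zeta(h)\,h\in\Pi_1 .
\]
This is the gradient of $s$ in logarithmic coordinates. We call $s$
\emph{admissible} if it is irreducible and no nonzero homogeneous
polynomial on $\Pi_1$ vanishes on all the vectors $v(\zeta)$ with
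$s(\zeta)=0$.

For square matrices over $\Lm[H]$, possibly of different sizes, we
write $A\sim_dA'$ if they present isomorphic left modules over
$(\Lm/I^d)[H]$. We call $A$ \emph{admissible of type $s$} if $s$ is
admissible and $A\sim_2\theta(p)$, where $p\in\Cx[\pi]$ maps to $s$.
The choice of $p$ does not matter, since
\begin{equation}\label{eq:linear}
\theta(p)\equiv\sum_h s_h(1+h)\,t^h\pmod{I^2}.
\end{equation}
In this case $\Delta_0(A)\doteq s$, and $\varphi A$ is admissible of
type $\varphi_*s$ for every $\varphi\in\cA$.

Let $A$ be admissible of type $s$. Choose $\zeta$ with $s(\zeta)=0$ and
$v(\zeta)\ne0$, and a linear form $\xi$ on $\Pi_1$ with
$\xi(v(\zeta))=1$. The substitution
\begin{equation}\label{eq:subst}
t^h\longmapsto\zeta(h)\exp\big(u\,\xi(h)\big)
\end{equation}
defines a homomorphism $\Lm[H]\to\Lm[[u]]$, with $u$ central. It sends
$s$ to $u$ plus terms of higher order. A \emph{root} of $A$ at $\zeta$
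is an element $U\in I$ such that the image of $A$ can be transformed
into $\operatorname{diag}(1,\dots,1,u+U)$ by multiplying on both sides
by invertible matrices. Any conjugate of a root by a unit of $\Lm$ is a
root. When we compare matrices of type $s$, we use the same $\zeta$ and
$\xi$ for all of them.

\begin{lemma}\label{lem:root}
Let $A$ be admissible of type $s$, and let $d\ge2$.
\begin{enumerate}
\item $A$ has a root at $\zeta$, and every root is $v(\zeta)+O(2)$.
\item If $A\sim_dA'$, where $d=\infty$ is allowed, then for each root
  $U$ of $A$ there is a root $U'$ of $A'$ with $U-U'\in I^d$.
\item Suppose that $A\sim_{d+1}p$ and $A'\sim_{d+1}p'$, where
  $p,p'\in\Lm[H]$. Suppose that $p-p'=fw+O(d+1)$ with $f\in\Cx[H]$ and
  $w\in\Pi_d$. Then $A$ and $A'$ have roots with
  $U-U'=f(\zeta)w+O(d+1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The ring $\Lm[[u]]$ is local. Since $\Delta_0(A)$ has a simple zero at
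$u=0$, the matrix $A$ has corank one over the residue field. Row and
column operations reduce it to $\operatorname{diag}(1,\dots,1,p)$,
where $p=\sum p_iu^i$ with $p_0\in I$ and $p_1$ a unit. The equation
\begin{equation}\label{eq:root}
\sum_i p_i(-U)^i=0
\end{equation}
has a unique solution $U\in I$, by successive approximation. Then
\[
p=\sum_i p_i\big(u^i-(-U)^i\big)
=\Big(\sum_i p_i\sum_{j<i}u^j(-U)^{i-1-j}\Big)(u+U),
\]
and the first factor is a unit. So $U$ is a root.

For any root $U$, the module presented by $A$ over $(\Lm/I^d)[[u]]$ is
$\Lm/I^d$, with $u$ acting as right multiplication by $-U$. This module
determines $U$ modulo $I^d$ up to conjugation by a unit, which proves
(2). The rest of (1) follows from (2), \eqref{eq:linear} and
\eqref{eq:root}.

By (2), it suffices to prove (3) for the solutions $U,U'$ of
\eqref{eq:root} belonging to $p,p'$. Here $p'_1=1+O(1)$, provided that
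$p'$ reduces to $s$ modulo $I$; we include this normalization in the
hypothesis of (3). Subtracting the two equations gives
\[
\sum_{i\ge1}p'_i\big((-U')^i-(-U)^i\big)=f(\zeta)w+O(d+1).
\]
If $U-U'\in I^r$, then the left side is $U-U'+O(r+1)$. The assertion
follows.
\end{proof}

\subsection{Stable primes}

By Lemma~\ref{lem:domain}, the $\fm$--adic order defines a discrete
valuation on $L_N$, which is invariant under $\cA$. Let $\cO_N$ be its
valuation ring and $k_N$ its residue field. The field $k_N$ consists of
the homogeneous fractions of degree zero in the fraction field of
$S_N$. Any nonzero element of $L_N[H]$ can be scaled to lie in
$\cO_N[H]$ and to have nonzero image in $k_N[H]$. We call this image
its \emph{reduction}. It is well defined up to a unit, and it is
multiplicative. Note also that irreducible elements of $\Cx[H]$ stay
irreducible in $k_N[H]$.

\begin{proposition}\label{prop:prime}
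Let $A$ be admissible of type $s$.
\begin{enumerate}
\item $\Delta_N(A)$ is the product of a prime $\alpha_N(A)\in L_N[H]$
  with reduction $s^N$ and an element whose reduction is a unit.
\item Suppose that $A'$ is also admissible of type $s$, and that
  $\alpha_N(A)\doteq\alpha_N(A')$. If $U,U'$ are roots of $A,A'$ at
  $\zeta$, then $\rho_N(U)$ and $\rho_N(U')$ have the same
  characteristic polynomial.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\hat\cO$ be the completion of $\cO_N$. Under \eqref{eq:subst}, the
element $\Delta_N(A)$ becomes a unit of $\hat\cO[[u]]$ times
\[
W(u)=\det(u+\rho_N(U)).
\]
This polynomial is monic and reduces to $u^N$. So it is the Weierstrass
polynomial of $\Delta_N(A)$.

The reduction of $\Delta_N(A)$ is $s^N$. If (1) fails, then
$\Delta_N(A)$ is a product of two elements of $\cO_N[H]$ whose
reductions are positive powers of $s$. By the Weierstrass preparation
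theorem, $W$ is a product of two monic polynomials of positive degree.
Choose $\varpi\in\fm\smallsetminus\fm^2$, with class $\varpi_1\in S_N$.
Then
\[
\varpi^{-N}W(\varpi z)=\det\big(z+\rho_N(U)/\varpi\big)\in\hat\cO[z]
\]
is also such a product, and the factors lie in $\hat\cO[z]$ because
$\hat\cO$ is integrally closed. Reducing, we obtain a factorization of
$\det(z+X_N(v(\zeta))/\varpi_1)$ over $k_N$. This contradicts
Lemma~\ref{lem:trace}(1), and (1) is proved.

An element of $\cO_N[H]$ whose image in $k_N[H]$ is a unit becomes a
unit of $\hat\cO[[u]]$. Hence $W$ is also the Weierstrass polynomial of
$\alpha_N(A)$, suitably scaled. This gives (2).
\end{proof}

Fix a non-principal ultrafilter $\cU$ on the positive integers. For
admissible $A$, the \emph{stable prime} $\alpha(A)$ is the class of the
sequence $(\alpha_N(A))_N$, where two sequences are identified if they
agree up to units for $\cU$--almost all $N$. A stable prime determines
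its type $s$ up to a unit. Let $\cP$ be the set of stable primes. By
\eqref{eq:delta}, the group $\cA$ acts on $\cP$, with
$\varphi\,\alpha(A)=\alpha(\varphi A)$. Inner automorphisms act
trivially, so $G$ acts on $\cP$.

Let $B$ be any square matrix over $\Lm[H]$ with $\Delta_0(B)\ne0$.
Consider distinct stable primes $\alpha^1,\dots,\alpha^r$, of types
$s_1,\dots,s_r$. For $\cU$--almost all $N$ the primes $\alpha^i_N$ are
distinct. If $m_{i,N}$ is the exponent of $\alpha^i_N$ in
$\Delta_N(B)$, then taking reductions shows that
\begin{equation}\label{eq:bound}
\prod_i s_i^{m_{i,N}}\quad\text{divides}\quad\Delta_0(B).
\end{equation}
So $\sum_im_{i,N}$ is at most the number of prime factors of
$\Delta_0(B)$, counted with multiplicity. It follows that the exponent
of $\alpha_N$ in $\Delta_N(B)$ has a constant value $m_\alpha$ for
$\cU$--almost all $N$, and that only finitely many $m_\alpha$ are
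nonzero. We define
\[
\dv B=\sum_{\alpha\in\cP}m_\alpha\,\alpha\in\Z\cP .
\]
Clearly $\dv(\varphi B)=\varphi\dv B$. If $A$ is admissible, then
$\dv A=\alpha(A)$.

\begin{proposition}\label{prop:cocycle}
The element
\[
\kappa(M)=\dv A_+(M)-\dv A_-(M)
\]
depends only on the image of $M$ in $G$. The resulting map
$\kappa\colon G\to\Z\cP$ is a crossed homomorphism, that is,
$\kappa(\varphi\psi)=\kappa(\varphi)+\varphi\,\kappa(\psi)$. It
vanishes on the image of $\mgn$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:product} gives
$\kappa(M\cdot M')=\kappa(M)+\sigma(M)\kappa(M')$. If $M'$ represents
the inverse of the image of $M$ in $G$, then Lemma~\ref{lem:inner}
gives $\kappa(M)=-\sigma(M)\kappa(M')$. For fixed $M'$, the right side
depends only on the image of $M$ in $G$. Finally, a mapping cylinder
has handle decompositions with no handles.
\end{proof}

\subsection{Rigidity of stable primes}

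\begin{theorem}\label{thm:rigid}
Let $A,A'$ be admissible of type $s$, and let $\varphi\in\cA$ satisfy
$\varphi_*=\id$.
\begin{enumerate}
\item If $\varphi\,\alpha(A)=\alpha(A)$, then $\varphi$ is inner.
\item Let $d\ge2$. Suppose that $A\sim_{d+1}p$ and $A'\sim_{d+1}p'$,
  where $p,p'\in\Lm[H]$ reduce to $s$ modulo $I$, and that
  \[
  p-p'=fw+O(d+1),\qquad f\in\Cx[H],\quad w\in\Pi_d .
  \]
  If $s$ does not divide $f$, and $\tr X_N(w)\ne0$ for all large $N$,
  then $\varphi\,\alpha(A)\ne\alpha(A')$.
\end{enumerate}
\end{theorem}

\begin{proof}
Both parts follow from the next statement.

\smallskip
\emph{Claim. Let $2\le d\le\infty$. If $A\sim_dA'$ and
$\varphi\,\alpha(A)=\alpha(A')$, then, after composition with an inner
automorphism, $\varphi$ is the identity modulo $I^d$.}
\smallskip

Composition with an inner automorphism does not affect the hypothesis.
Suppose that $\varphi$ is the identity modulo $I^r$, as it is for
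$r=2$. Then $\varphi-\id$ maps $I^2$ into $I^{r+1}$, so it induces a
linear map $E\colon\Pi_1\to\Pi_r$. Since $\varphi$ preserves primitive
elements, $E$ takes values in $\fl_r$.

Suppose that $r<d$. Let $\zeta$ be any zero of $s$ with
$v=v(\zeta)\ne0$. Choose roots $U,U'$ of $A,A'$ at $\zeta$ with
$U-U'\in I^d$. Since $\varphi_*=\id$, the element $\varphi(U)$ is a
root of $\varphi A$ at $\zeta$, and
\[
\varphi(U)-U'=E(v)+O(r+1).
\]
There are infinitely many $N$ with
$\alpha_N(\varphi A)\doteq\alpha_N(A')$. For these,
Proposition~\ref{prop:prime}(2) gives
$\tr\rho_N\big(\varphi(U)^{k+1}-(U')^{k+1}\big)=0$ for all $k\ge0$. The
term of degree $r+k$ yields
\[
\tr X_N\big(E(v)\,v^k\big)=0.
\]
For fixed $N$ and $k$ this is a homogeneous polynomial condition on
$v$. As $s$ is admissible, it holds for every $v\in\Pi_1$. By
Lemmas~\ref{lem:trace}(3) and~\ref{lem:pointwise}, we have
$E=[\,\cdot\,,y]$ for some $y\in\fl_{r-1}$. Lift $y$ to a primitive
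element of $I^{r-1}$, and compose $\varphi$ with conjugation by its
exponential. The result is the identity modulo $I^{r+1}$. The claim
follows by induction. If $d=\infty$, the product of the conjugating
elements converges in the Malcev completion.

Part (1) is the claim with $A'=A$ and $d=\infty$.

For (2), suppose that $\varphi\,\alpha(A)=\alpha(A')$. By the claim we
may assume that $\varphi$ is the identity modulo $I^d$. Let
$E\colon\Pi_1\to\fl_d$ be as above. Since $s$ is irreducible and does
not divide $f$, it has a zero $\zeta$ with $v(\zeta)\ne0$ and
$f(\zeta)\ne0$. Lemma~\ref{lem:root}(3) provides roots with
\[
\varphi(U)-U'=E(v(\zeta))+f(\zeta)w+O(d+1).
\]
For infinitely many $N$ the left side has trace zero under $\rho_N$.
The element $E(v(\zeta))$ is a sum of commutators. Hence
$\tr X_N(w)=0$ for infinitely many $N$, a contradiction.
\end{proof}

\section{Constructions and computation}
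\label{sec:examples}

We now construct homology cylinders $M$ for which $\kappa(M)$ is the
difference of two stable primes in different orbits. Fix an integer
$q\ge7$, and put $\Gamma=\pi/\pi_q$. This group is torsion-free
\cite{La70}. Modulo $I^q$ the map $\theta$ is defined on $\Z[\Gamma]$,
and all computations in this section take place modulo $I^q$.

\subsection{Surgery on a knot}

Let $\tilde\Sg$ be the $\Gamma$--cover of $\Sg$. Its first homology is
the abelianization of $\pi_q$, with $\Gamma$ acting by conjugation. It
carries the intersection form
\[
\lambda(\ell,\ell')=\sum_{\gamma\in\Gamma}(\ell\cdot\gamma\ell')\,\gamma
\in\Z[\Gamma].
\]
This form is skew-hermitian, and
$\lambda(a\ell,b\ell')=a\,\lambda(\ell,\ell')\,\bar b$ for
$a,b\in\Z[\Gamma]$. It is computed by a signed sum over intersection
points in $\Sg$. So it is compatible with inclusions of subsurfaces and
with passage to quotients of $\Gamma$.

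The next proposition adapts Levine's surgery realization of Alexander
polynomials \cite{Le65}.

\begin{proposition}\label{prop:surgery}
Let $\ell\in H_1(\tilde\Sg)$, and let $p\in\Z[\Gamma]$ have
augmentation $1$ and satisfy $p-\bar p=\lambda(\ell,\ell)$. Then there
is a homology cylinder $M$ which acts trivially on $\Gamma$ and
satisfies
\[
A_+(M)\sim_q\theta(p),\qquad A_-(M)\sim_q\theta(\bar p).
\]
If $g=0$, then $M$ can be taken to be the exterior of a framed string
link in $D^2\times[0,1]$.
\end{proposition}

\begin{proof}
Choose a framed knot $K\subset\Sg\times[0,1]$ with a closed lift
$\tilde K$ representing $\ell$. Let $\tilde K'$ be the push-off of
$\tilde K$. For disjoint cycles $z,z'$ in $\tilde\Sg\times(0,1)$, let
$\lk_\pm(z,z')$ be the signed number of crossings at which $z$ is the
strand nearer to $\tilde\Sg_\pm$. Then $\lk_-(z,z')=\lk_+(z',z)$. We
choose the sign convention for intersection numbers so that
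$\lk_+(z,z')-\lk_-(z,z')=z\cdot z'$. The elements
\[
p_\pm=\sum_\gamma\lk_\pm(\tilde K',\gamma\tilde K)\,\gamma
\]
therefore satisfy $p_-=\bar p_+$ and $p_+-p_-=\lambda(\ell,\ell)$.

It follows that $p-p_+$ is fixed by the involution. As $\Gamma$ is
torsion-free, $p-p_+$ is an integer plus a sum of terms
$\pm(\gamma+\gamma^{-1})$ with $\gamma\ne1$. To add such a term to
$p_+$, take a knot representing $\gamma$ in a slab lying above $K$. Let
$J$ be a Whitehead double of it, and join $J$ to $K$ by a vertical
band, through which the companion is based. The lifts of $J$ are
null-homologous in the preimage of the companion solid torus, and
adjacent lifts link once, with the sign determined by the clasp. Thus
$\ell$ is unchanged, and $p_+$ changes by $\pm(\gamma+\gamma^{-1})$
plus an integer. After repeating this and adjusting the framing, we
have $p_+=p$.

Let $Y$ be the exterior of $K$ and let $M$ be the result of surgery.
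The projection $\pi_1(Y)\to\Gamma$ kills the meridian and the
longitude. It therefore extends over $M$, and it restricts to the
quotient map on both $\Sg_+$ and $\Sg_-$. By excision,
$H_1(Y,\Sg_\pm;\Z[\Gamma])$ is free of rank one on the meridian $\mu$.
The vertical annulus from $\tilde K'$ to $\tilde\Sg_\pm$ shows that the
class of $\tilde K'$ is $p_\pm\mu$. Hence
\[
H_1(M,\Sg_\pm;\Z[\Gamma])\cong\Z[\Gamma]/\Z[\Gamma]\,p_\pm .
\]
Since $p$ has augmentation $1$, we get $H_1(M,\Sg_\pm)=0$, and $M$ is a
homology cylinder by duality. By Stallings' theorem, the map
$\pi_1(M)\to\Gamma$ identifies the $q$-th lower central quotient with
$\Gamma$. So $M$ acts trivially on $\Gamma$, and modulo $I^q$ the map
$\theta_M$ is this map followed by $\theta$. This gives the assertions
about $A_\pm(M)$.

If $g=0$, regard $\Sg\times[0,1]$ as the exterior of the trivial string
link in $D^2\times[0,1]$. By crossing changes, choose the original knot
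and all the companions to be unknotted in this ball, and use untwisted
doubles. The final knot is then a connected sum of unknots. Its framing
in the ball is the augmentation of $p$, which is $1$. So surgery turns
the ball into a ball.
\end{proof}

\subsection{A nonzero self-intersection}

If $g\ge1$, let $x,y\in\pi$ be standard generators of an embedded
one-holed torus $\Sg_0$, and put $e=3$. If $g=0$, let $x,y$ be standard
generators of an embedded pair of pants $\Sg_0$, represented by two
boundary circles of $\Sg$, and put $e=2$. In both cases
$H_1(\Sg_0)\to H$ is injective. Put $c=[x,y]=xyx^{-1}y^{-1}$. Then
\[
\theta(c-1)=C+O(3),
\]
where $C\in\fl_2$ is the bracket of the classes of $x$ and $y$.

\begin{lemma}\label{lem:self}
\leavevmode
\begin{enumerate}
\item $\tr X_N(C^e)\ne0$ for $N\ge3$.
\item There are $\ell\in H_1(\tilde\Sg)$ and $0\ne f\in\Cx[H]$ such
  that
  \[
  \theta(\lambda(\ell,\ell))=f\,C^e+O(2e+1).
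  \]
  If $g\ge1$, then $\bar f=f$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every complex matrix of trace zero is a commutator. So we can send
the classes of $x,y$ to two matrices whose commutator is
$\operatorname{diag}(1,1,-2,0,\dots,0)$. The square and the cube of
this matrix have nonzero trace. This assignment extends to a
representation of $\Pi$. For $n=0$, send a second symplectic pair to
the same matrices in the opposite order, and the remaining generators
to zero.

(2) Let $\ell_0$ be the class of $[x,[x,\dots,[x,c]\dots]]\in\pi_q$. We
show that
\begin{equation}\label{eq:ell0}
\theta(\lambda(\ell_0,\ell_0))=f_0\,C^{e-2}+O(2e-3),
\qquad 0\ne f_0\in\Cx[H].
\end{equation}
Then $\ell=(c-1)\ell_0$ has the required property, with $f=-f_0$.

Suppose that $g=0$. In the universal abelian cover we have
$\ell_0=(x-1)^{q-2}c$. So it suffices to see that $c$ has nonzero
self-intersection in $\Z[H_1(\Sg_0)]$. Take a unitary character of
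$H_1(\Sg_0)$ which is nontrivial on all three boundary circles. The
twisted first homology of $\Sg_0$ is one-dimensional and is spanned by
$c$. Its intersection form is nonsingular, since the boundary is
acyclic. This proves \eqref{eq:ell0}.

Suppose that $g\ge1$. We may compute in $\Sg_0$, with coefficients in
the group ring of the Heisenberg group, the largest quotient of
$\pi_1(\Sg_0)$ in which $c$ is central. There $\ell_0=(x-1)^{q-3}w$,
where $w=[x,c]$. The universal abelian cover of $\Sg_0$ is planar, so
$\lambda(w,w)$ lies in the ideal generated by $c-1$. Thus
$\theta(\lambda(w,w))=f_1C+O(3)$ for some $f_1\in\Cx[H]$.

The lift of $w=(xcx^{-1})c^{-1}$ to this planar cover is homotopic to a
figure eight around two adjacent holes. Its single double point shows
that the part of $\lambda(w,w)$ supported on the powers of $c$ is
$\pm(c-c^{-1})$. Hence the constant coefficient of $f_1$ is $\pm2$, and
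\eqref{eq:ell0} follows. Finally, the involution sends $c-1$ to
$-(c-1)$ to leading order, and $\lambda$ is skew-hermitian. So
$\bar f_0=f_0$.
\end{proof}

\subsection{The homology cylinders $M_k$}

Choose a basis $h_1,\dots,h_\nu$ of $H$, and write $t_i=t^{h_i}$. If
$g\ge1$, we require that $h_1\cdot h_i\ne0$ for all $i\ge2$. Such a
basis is obtained from a standard one which begins with a symplectic
pair by adding the second vector to all later vectors. For $k\ge1$ put
\[
s_k=1-2k\sum_{i=1}^\nu i\,(t_i+t_i^{-1}-2).
\]

\begin{lemma}\label{lem:sk}
Each $s_k$ is admissible. If $\varphi\in G$ and
$\varphi_*s_k\doteq s_l$, then $k=l$ and $\varphi_*=\pm\id$.
\end{lemma}

\begin{proof}
Up to a unit, $s_k$ equals $t_1^2-at_1+1$, where $a$ is a Laurent
polynomial in $t_2,\dots,t_\nu$ with at least three terms. If this
quadratic were reducible, its roots would be units, and $a$ would have
at most two terms. So $s_k$ is irreducible.

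Put $t_i=\exp(z_i)$ with $z\in\R^\nu$. The zero set of $s_k$ becomes
\[
4k\sum_i i\,(\cosh z_i-1)=1,
\]
which is the smooth boundary of a compact convex body. The gradient
takes every real direction on it. Hence $s_k$ is admissible.

Both $\varphi_*s_k$ and $s_l$ are fixed by the involution and equal $1$
at $t=1$. So if they agree up to a unit, they are equal. Comparing
coefficients gives $k=l$ and $\varphi_*h_i=\pm h_i$. If $g\ge1$, the
signs agree because the intersection form is preserved. If $g=0$, we
already know that $\varphi_*=\id$.
\end{proof}

Choose an involution $\iota$ of $\pi$ which induces $-\id$ on $H$. For
$n>0$, invert each element of a free basis. For $n=0$, use a
hyperelliptic involution fixing the base point. We regard $\iota$ as an
element of $\cA$; it need not come from a homology cylinder. Choose
$\gamma_i\in\pi$ representing $h_i$, take $\ell$ and $f$ from
Lemma~\ref{lem:self}, and put
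\begin{align*}
p_k^0&=1-k\sum_{i=1}^\nu i\,\big(\gamma_i+\gamma_i^{-1}
  +\iota(\gamma_i)+\iota(\gamma_i)^{-1}-4\big),\\
p_k&=p_k^0+2\lambda(\ell,\ell)+x(c-1)^3+(c^{-1}-1)^3x^{-1}.
\end{align*}
The element $p_k^0$ is fixed by the involution of the group ring and by
$\iota$. The term $2\lambda(\ell,\ell)$ breaks the first symmetry, and
the last two terms break the second.

The element $p_k$ has augmentation $1$, and
$p_k-\bar p_k=\lambda(2\ell,2\ell)$. Let $M_k$ be the homology cylinder
given by Proposition~\ref{prop:surgery}. Both $p_k$ and $\bar p_k$ map
to $s_k$ in $\Z[H]$, so the matrices $A_\pm(M_k)$ are admissible of
type $s_k$. Writing $\alpha_k^\pm=\alpha(A_\pm(M_k))$, we have
\begin{equation}\label{eq:kappa}
\kappa(M_k)=\alpha_k^+-\alpha_k^- .
\end{equation}

\begin{theorem}\label{thm:realization}
There is $k_0$ such that the stable primes $\alpha_k^+$ and
$\alpha_k^-$, for $k\ge k_0$, all lie in different $G$--orbits, and
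each such $\alpha_k^+$ has trivial stabilizer in $G$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:sk}, stable primes with different indices $k$ lie in
different orbits. Suppose that $\varphi\in\cA$ represents an element of
$G$ and that $\varphi\,\alpha_k^+\in\{\alpha_k^+,\alpha_k^-\}$. The
same lemma gives $\varphi_*=\pm\id$. We must show that, for large $k$,
the automorphism $\varphi$ is inner and
$\varphi\,\alpha_k^+\ne\alpha_k^-$. Note that a nonzero element of
$\Cx[H]$ is divisible by only finitely many $s_k$.

If $g=0$, then $\varphi_*=\id$ and
\[
\theta(p_k)-\theta(\bar p_k)=4f\,C^2+O(5).
\]
By Lemma~\ref{lem:self}(1), Theorem~\ref{thm:rigid} gives both
assertions as soon as $s_k$ does not divide $f$.

Suppose that $g\ge1$, and put $f'=t^{[x]}-t^{-[x]}$. The automorphism
$\iota$ fixes $C$ and $f$, and changes the sign of $f'$. Therefore
\begin{align*}
\theta(p_k)-\theta(p_k^0)&=(2f+f')\,C^3+O(7),\\
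\theta(\bar p_k)-\theta(p_k^0)&=(-2f+f')\,C^3+O(7),\\
\iota\theta(p_k)-\theta(p_k^0)&=(2f-f')\,C^3+O(7).
\end{align*}
These three lines correspond to $A_+(M_k)$, $A_-(M_k)$ and
$\iota A_+(M_k)$. The three coefficients are distinct, because $f$ and
$f'$ are nonzero, $\bar f=f$ and $\bar f'=-f'$. Take $k$ so large that
$s_k$ divides none of their differences. By
Theorem~\ref{thm:rigid}(2), no element of $\cA$ which is trivial on $H$
carries one of $\alpha_k^+$, $\alpha_k^-$, $\iota\alpha_k^+$ to
another.

Since $\varphi\,\alpha_k^+=(\varphi\iota)(\iota\alpha_k^+)$, this
excludes $\varphi_*=-\id$. Hence $\varphi_*=\id$ and
$\varphi\,\alpha_k^+\ne\alpha_k^-$. So $\varphi$ fixes $\alpha_k^+$,
and it is inner by Theorem~\ref{thm:rigid}(1).
\end{proof}

\section{Epimorphisms onto free groups}
\label{sec:free}

\subsection{Crossed homomorphisms and free factors}

We use the following consequence of the almost stability theorem
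\cite[Theorem~III.8.5]{DD89}. It is a special case of
\cite[Theorem~5.4]{DD07}. The group need not be finitely generated.

\begin{theorem}[Dicks--Dunwoody]\label{thm:DD}
Let $G$ be any group, and let $\delta\colon G\to\Z[G]$ be a crossed
homomorphism. Then $G$ acts, without inversions and with finite edge
stabilizers, on a tree whose vertex set is $\Z[G]$ with the action
$\varphi\cdot a=\varphi a+\delta(\varphi)$.
\end{theorem}

The next statement is a form of the known criterion for free factors in
terms of the augmentation ideal; compare \cite[Chapter~IV]{DD89}. We
include a proof, since we need to locate the kernel.

\begin{proposition}\label{prop:factor}
Let $G$ be a group, and let $\kappa'$ be a crossed homomorphism from
$G$ to a free $\Z[G]$--module with basis $\{e_k\}$. Suppose that
$\kappa'(x_k)=e_k$ for some elements $x_k\in G$. Then the $x_k$ form a
basis of a free subgroup $F$, and $G=F*G'$ for a subgroup $G'$ which
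contains a conjugate of $\{\varphi\in G\mid\kappa'(\varphi)=0\}$.
\end{proposition}

\begin{proof}
Let $F$ be the subgroup generated by the $x_k$. A word in the $x_k$
traces a path in the Cayley graph of $F$, and the value of $\kappa'$ on
this word is the corresponding $1$--chain in $\bigoplus_k\Z[F]e_k$. A
closed path gives $\kappa'(1)=0$. So the Cayley graph has trivial first
homology and is a tree. Thus $F$ is free on the $x_k$.

Let $j$ be the module homomorphism to $\Z[G]$ with $j(e_k)=x_k-1$, and
put
\[
\delta(\varphi)=\varphi-1-j\kappa'(\varphi).
\]
This is a crossed homomorphism which vanishes on $F$. Conversely, if
$\delta(\varphi)=0$, then $\varphi-1$ lies in the left ideal generated
by the $x_k-1$. It then annihilates the trivial coset in $\Z[G/F]$, so
$\varphi\in F$.

Consider the tree of Theorem~\ref{thm:DD}. We have just seen that the
vertex $0$ has stabilizer $F$. Since $F$ is torsion-free, the edges at
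this vertex have trivial stabilizers. By Bass--Serre theory
\cite{Se80}, we get $G=F*G'$, where $G'$ is the fundamental group of
the quotient graph of groups with the vertex group $F$ replaced by the
trivial group. The stabilizer of any vertex outside the orbit of $0$ is
conjugate into $G'$.

The action on vertices preserves the augmentation, so $-1$ is such a
vertex. We have $\varphi\cdot(-1)=-1-j\kappa'(\varphi)$. Thus $-1$ is
fixed by every $\varphi$ with $\kappa'(\varphi)=0$.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:split}}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $\kappa'$ be the crossed homomorphism $\kappa$ of
Proposition~\ref{prop:cocycle}, followed by the projection of $\Z\cP$
onto the span of the orbits of the $\alpha_k^+$ with $k\ge k_0$. By
Theorem~\ref{thm:realization}, this span is a free $\Z[G]$--module with
basis $\{\alpha_k^+\}$. By the same theorem and \eqref{eq:kappa}, we
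have $\kappa'(M_k)=\alpha_k^+$. Since $\kappa'$ vanishes on the image
of $\mgn$, Proposition~\ref{prop:factor} gives the required
decomposition. The images of the $M_k$ with $k\ge k_0$ form a basis of
the free factor.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Phi$ be the composition
\[
\hgn\longrightarrow G=F_\infty*G'\longrightarrow F_\infty,
\]
where the second map kills $G'$. It is onto, and it is trivial on
$\mgn$. Every countable group is a quotient of $F_\infty$.
\end{proof}

\begin{remark}
The map $\Phi$ kills much more than $\mgn$. By duality,
$\Delta_0(A_-(M))\doteq\overline{\tau(M)}$. The Newton polytope of
$s_k$ has dimension $\nu$. So \eqref{eq:bound} shows that
$\kappa'(M)=0$, and hence $\Phi(M)=1$, whenever the Newton polytope of
$\tau(M)$ has smaller dimension. This includes homology spheres, knots
tied along a curve, and all homology cylinders supported on a connected
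subsurface whose first homology does not span $H\otimes\mathbb{Q}$.
\end{remark}

\section{The Torelli subgroup and string links}
\label{sec:sub}

Let $\hgn[q]$ be the kernel of the action of $\hgn$ on $\pi/\pi_q$.
Here the base point lies on the boundary if $n>0$, and the action is an
outer action if $n=0$. These subgroups form the Johnson filtration, and
$\hgn[2]$ is the Torelli subgroup of \cite[Section~7]{CFK11}.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
(1) The integer $q\ge7$ in Section~\ref{sec:examples} was arbitrary,
and the $M_k$ lie in $\hgn[q]$ by Proposition~\ref{prop:surgery}. The
corresponding map $\Phi$ is therefore surjective on $\hgn[q]$, and on
all earlier terms of the filtration.

(2) Taking exteriors defines a homomorphism from the smooth or
topological concordance group of framed $m$--component string links to
$\mathcal{H}_{0,m+1}$. By Proposition~\ref{prop:surgery} we can choose
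the $M_k$ in its image, so its composition with $\Phi$ is onto. Framed
pure braids are sent to mapping classes, so the composition kills them.
In particular it is independent of the framing. It therefore descends
to the quotient in the statement.
\end{proof}

\section{Questions}

The following problems are left open.

\begin{enumerate}
\item Is $\mathcal{H}_{1,0}/\langle\mathcal{M}_{1,0}\rangle$
  non-abelian? Our method says nothing here, because
  $G_{1,0}=\operatorname{SL}_2(\Z)$.
\item Is $G_{g,n}$ a free product of freely indecomposable groups? If
  so, what are the factors?
\item Does the smooth group $\hgn$ have a homomorphism to a free group
  whose restriction to the kernel of the map to the topological group
  has non-abelian image?
\end{enumerate}

\end{document}
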